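\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathcal]{euscript}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{constr}[subsubsection]{Construction}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\T}{\mathbf T}
\newcommand{\bS}{\mathbf S}
\newcommand{\bP}{\mathbf P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sF}{\mathcal F}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sN}{\mathcal N}
\newcommand{\sC}{\mathcal C}
\newcommand{\MGL}{\mathrm{MGL}}
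\newcommand{\MU}{\mathrm{MU}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\amp}{\mathrm{amp}}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\fc}{\mathrm{fc}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hilb}{\mathrm{Hilb}^{\mathrm{flci}}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Algebraic cobordism and the moduli of local complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic zero. We prove that, for every $d\geq 0$, the group completion of the moduli stack of flat projective local complete intersections of dimension $d$ is motivically equivalent to $\Omega^\infty_{\PP^1}\Sigma^{-d}_{\PP^1}\MGL$. Over $\CC$, this yields a Madsen--Weiss theorem for singular projective schemes of any dimension: the group completion of their moduli space is $\Omega^{\infty+2d}\MU$, and its rational cohomology is freely generated by $\kappa$-classes.

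The main geometric step is a flattening theorem. It says that enlarging this classical stack to the stack of all projective quasi-smooth derived schemes does not change its motivic group completion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove two theorems about families of projective schemes over a field $k$ of characteristic zero:
\begin{itemize}
\item flat families of local complete intersections of dimension $d$ model the space of algebraic cobordism of weight $-d$;
\item families of quasi-smooth derived schemes of nonnegative virtual dimension can be made flat by cobordisms, in a homotopically unique way.
\end{itemize}
They are stated in \S\ref{ssec:main} and \S\ref{ssec:flat}, and their topological content is explained in \S\ref{ssec:top}.

\subsection{Moduli of local complete intersections}\label{ssec:main}

For $d\geq 0$, let $\sS_d$ be the presheaf that sends a $k$-scheme $X$ to the groupoid of projective syntomic morphisms $f\colon Z\to X$ of relative dimension $d$. These are the flat projective families whose fibers are local complete intersections of pure dimension $d$. The fibers may be disconnected or nonreduced. Disjoint union makes $\sS_d$ a commutative monoid.

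Elmanto, Hoyois, Khan, Sosnilo, and Yakerson identified the motivic group completion of $\sS_0$ with $\Omega^\infty_\T\MGL$, and they described $\Omega^\infty_\T\Sigma^n_\T\MGL$ for $n>0$ by finite derived schemes \cite{Mod}. They left open the negative weights, where the Lazard ring lives, and suggested that derived schemes of positive dimension should provide a model \cite[\S1.4, Question 3.3.16]{Mod}. We show that classical schemes already suffice.

\begin{thm}\label{thm:main}
For every $d\geq 0$, there is an equivalence of commutative monoids in motivic spaces
\[
L_{\mathrm{zar}}L_{\A^1}\sS_d^\gp\simeq\Omega^\infty_\T\Sigma^{-d}_\T\MGL .
\]
It sends a family $f\colon Z\to X$ over a smooth scheme to $f_!(1)\in\MGL^{-2d,-d}(X)$.
\end{thm}

For example, if $K/k$ is a finitely generated field extension, then
\[
\pi_n\,|\sS_d(\Delta^\bullet_K)|^\gp\simeq\MGL_{2d+n,d}(K)\qquad\text{for all }n\geq 0.
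\]
The only homotopies on the left are flat deformations over affine spaces. Neither a formal group law nor a double point relation is imposed.

\subsection{Flattening}\label{ssec:flat}

Let $Y$ be a smooth projective $k$-scheme and $d\in\Z$. A \emph{cycle of dimension $d$} over $X$, with target $Y$, is a projective quasi-smooth morphism of derived schemes $Z\to X$ of relative virtual dimension $d$, together with a $k$-morphism $Z\to Y$. We call it \emph{tight} if its fibers have dimension at most $\max(d,0)$. For $d\leq 0$, tight means finite. For $d\geq 0$, it means that $Z$ is classical and syntomic over $X$, by the proof of \cite[Lemma 2.2.1]{Mod}. Let $\sP_d(Y)$ be the presheaf of cycles and $\sS_d(Y)\subset\sP_d(Y)$ that of tight cycles. We omit $Y$ when it is a point.

\begin{thm}\label{thm:flat}
For all $d\in\Z$ and all smooth projective $Y$, the inclusion $\sS_d(Y)\subset\sP_d(Y)$ is a motivic equivalence after group completion.
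\end{thm}

Together, the two theorems answer both parts of \cite[Question 3.3.16]{Mod} for $\MGL$ in characteristic zero, with projective in place of proper morphisms. For arbitrary tangential structures, the second part of that question has a negative answer (Proposition~\ref{prop:counter}).

The proof has three geometric steps. We first write down two flat families of curves with the same nonreduced special fiber. They show that the double point relation follows from deformation invariance, and that it does so through flat families. Next, blowing up a cycle inside a smooth ambient space lowers the excess dimension of its fibers by one. We recover the cycle from the blow-up by an intersection pairing, which is multilinear modulo cycles of smaller dimension. This gives Theorem~\ref{thm:flat} by induction on $d$. Finally, a generic projection shows that every cycle of positive dimension is decomposable over the Lazard ring. The Hopkins--Morel theorem turns this into Theorem~\ref{thm:main}.

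\subsection{Analogies with topology}\label{ssec:top}

Let $k=\CC$ and let $B_d$ be the complex realization of $\sS_d$. Thus $B_d$ is the homotopy colimit of the spaces $X(\CC)$, taken over all families $Z\to X$ in $\sS_d$ with smooth base.

\begin{cor}\label{cor:top}
There is an equivalence of infinite loop spaces $B_d^\gp\simeq\Omega^\infty\Sigma^{-2d}\MU$. In particular, $\pi_nB_d^\gp\simeq\MU_{2d+n}$. The integral cohomology of each component is torsion-free and concentrated in even degrees. Its rational cohomology is the polynomial ring on the classes
\[
\kappa_c=f_*\,c(T_f),
\]
where $T_f$ is the virtual tangent bundle and $c$ ranges over the monomials of degree $>d$ in the Chern classes $c_1,c_2,\dotsc$.
\end{cor}

By the group completion theorem, this computes the stable homology $H_*(B_d)[\pi_0^{-1}]$. It is an analog of the theorem of Madsen and Weiss on smooth curves \cite{MW}. In higher dimensions, the known forms of their theorem, such as \cite{GMTW}, concern differentiable manifolds and rest on cutting along real hypersurfaces. Corollary~\ref{cor:top} concerns an algebraic moduli problem, and degeneration takes the place of cutting. We do not prove a stability range, and we do not decide whether the group completion can be omitted after discarding the empty scheme.

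\subsection{Related work}

On the level of $\pi_0$, geometric presentations of algebraic cobordism are due to Levine and Morel \cite{LM} and to Levine and Pandharipande \cite{LP}; Levine compared them with $\MGL$ \cite{Lev}. Presentations by derived schemes were developed by Lowrey and Sch\"urg \cite{LS} and by Annala and Yokura \cite{Ann,AY}. Buchanan has announced that Annala's groups agree with $\MGL^{2*,*}$ for smooth quasi-projective schemes over perfect fields \cite{Buc}. All these presentations impose relations beyond deformation invariance and allow nonflat generators, and they do not describe higher homotopy groups. Ebert and Giansiracusa used Pontryagin--Thom maps to detect homology classes in the moduli of stable curves \cite{EG}.

Theorem~\ref{thm:flat} is a cobordism analog of Suslin's equidimensionality theorem for algebraic cycles \cite{Sus}. Koll\'ar and Voisin proved that Chow groups are generated by flat pushforwards of products of divisors \cite{KV}, and Huang extended this to cobordism groups \cite{Hua}. Our use of blow-ups to improve fiber dimensions comes from \cite{KV}. The pairing of \S\ref{ssec:pairing} is modeled on the intersection bundles of Deligne and Elkik \cite{Elk}. The use of closed gluing to compute $\A^1$-localizations follows \cite{Loops,Mod}.

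\subsection{Conventions and notation}

We use the notation of \cite{Mod}; in particular, $\T=\A^1/(\A^1-0)$. We write $f_n$ for the $n$-effective cover, and we identify grouplike commutative monoids with connective spectra. All schemes are quasi-compact and separated, and targets $Y$ are equidimensional. A morphism is \emph{projective} if it is proper and admits a relatively ample line bundle. We write $\PP(\sE)$ for the scheme of invertible quotients of $\sE$.

Fiber products, zero loci $V(s)$, and blow-ups are derived. Recall from \cite{KR} that the blow-up of a quasi-smooth closed immersion with conormal sheaf $\sN$ is projective, quasi-smooth, and stable under base change. Its exceptional divisor $E$ is $\PP(\sN)$, and $\sO(-E)|_E=\sO(1)$.

The letter $K$ denotes a finitely generated extension of $k$. Auxiliary smooth varieties are always defined over $k$.

\section{Families over polyhedra}

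In this section we reduce questions about homotopy groups to questions about single families over singular affine schemes. We list our inputs in \S\ref{ssec:inputs}, carry out the reduction in \S\ref{ssec:poly}, and record a Bertini lemma in \S\ref{ssec:bertini}.

\subsection{Recollections}\label{ssec:inputs}

For a presheaf $\sF$ on $k$-schemes, write $|\sF|=|\sF(\Delta^\bullet_K)|$.

Projective quasi-smooth morphisms are stable under composition, base change, and products. They are therefore the left legs in a symmetric monoidal $\infty$-category of spans, which we may grade by virtual dimension. Restricting representable presheaves, we see that $\sP_d(Y)$ has finite syntomic transfers, hence framed transfers, and that $\sP_*$ is a graded commutative algebra. The subpresheaves $\sS_d(Y)$ are stable under these transfers. Let $\bS_d(Y)$ and $\bP_d(Y)$ be the associated framed suspension spectra in $\SH(k)$. We use the following known results.

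\begin{enumerate}
\item[(A)] \emph{Recognition} \cite[Theorems 3.4.11 and 3.5.14]{Loops}. The framed suspension spectrum of $\sF$ is very effective, and its infinite loop space is $L_{\mathrm{zar}}L_{\A^1}\sF^\gp$. For the presheaves above, the value of this space at $K$ is $|\sF|^\gp$. Equivalences of very effective spectra are detected on these values, as $K$ varies.

\item[(B)] \emph{Finite schemes} \cite[Theorems 3.1.3 and 3.3.10]{Mod}. There is an equivalence of commutative algebras $\bS_0\simeq\MGL$. Let $\tau\colon\T\to\bS_{-1}$ be the class of the origin in $\A^1$. For $d\leq 0$, the products $\bS_d\otimes Y_+\to\bS_d(Y)$ and $\tau\colon\T\otimes\bS_d\to\bS_{d-1}$ are equivalences.

\item[(C)] \emph{Fundamental classes} \cite{DJK,Khan}. A proper quasi-smooth morphism $f\colon Z\to X$ induces Gysin maps $f_!$ in the cohomology with coefficients in any $\MGL$-module. They are compatible with base change, composition, and products. A morphism $g\colon Z\to Y$ defines a class in $(\MGL\otimes Y_+)^{0,0}(Z)$, and we call $f_!(g)$ the \emph{fundamental class}. By \cite[Remarks 3.3.14 and 3.3.15]{Mod}, the fundamental classes of finite syntomic cycles over smooth schemes come from a morphism of commutative monoids
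\[
\fc\colon\sS_0(Y)\to\Omega^\infty_\T(\MGL\otimes Y_+),
\]
which is a motivic equivalence after group completion.

\item[(D)] \emph{Geometric cobordism} \cite{LM,LP}. For $U$ smooth and quasi-projective, $\Omega^*(U)$ is generated by projective morphisms from smooth schemes, modulo double point relations. It is an oriented cohomology theory, and $\Omega_*(k)$ is the Lazard ring. If $U$ is connected and $\alpha\in\Omega^0(U)$ has generic degree $m$, then $\alpha-m$ lies in $\Omega_{>0}(k)\cdot\Omega^{>0}(U)$ \cite[\S4.4]{LM}; in particular, it is nilpotent.

\item[(E)] \emph{The Hopkins--Morel theorem} \cite{Hoy}. Fundamental classes give $\Omega_*(k)\simeq\MGL_{2*,*}(k)$. This ring has polynomial generators $x_i$ of degree $i\geq 1$ such that $\MGL/(x_1,x_2,\dotsc)\simeq H\Z$. The $n$th slice of $\MGL$ is $\Sigma^n_\T H\Z\otimes\Omega_n(k)$.
\end{enumerate}

\subsection{Polyhedra}\label{ssec:poly}

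For a finite ordered simplicial complex $J$, let $T_J$ be the affine $K$-scheme obtained by gluing the algebraic simplices $\Delta^n_K$ according to $J$. A section of $\sF$ over $T_J$ defines a map $J\to|\sF|$, and a section over $T_J\times\A^1$ defines a homotopy. Recall that $\sF$ satisfies \emph{closed gluing} if $\sF(\varnothing)\simeq *$ and $\sF$ takes pushouts along closed immersions to pullbacks.

\begin{lem}\label{lem:approx}
Let $\sF'\subset\sF$ be presheaves satisfying closed gluing. Every map from a finite polyhedral pair to $(|\sF|,|\sF'|)$ is homotopic, for some triangulation $(J,J_0)$, to the map defined by a section of $\sF$ over $T_J$ that lies in $\sF'$ over $T_{J_0}$.
\end{lem}

\begin{proof}
By induction on skeleta, choose a trivial Kan fibration $X_\bullet\to\sF(\Delta^\bullet_K)$ whose source is a simplicial set. Let $X'_\bullet$ be the preimage of $\sF'(\Delta^\bullet_K)$. The pair $(X_\bullet,X'_\bullet)$ realizes to $(|\sF|,|\sF'|)$ by \cite[Theorem A.5.3.1]{SAG}. After barycentric subdivision, the given map is homotopic to a simplicial map into this pair. The resulting compatible sections over simplices glue.
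\end{proof}

\begin{lem}\label{lem:acyclic}
Let $A$ be a commutative monoid in spaces and $x\in\pi_nA^\gp$, with $n\geq 1$. There exist a finite complex $J$, a map $p\colon J\to S^n$ admitting a stable section, and a map $z\colon J\to A$, such that $xp-z\colon J\to A^\gp$ is homotopic to a constant.
\end{lem}

\begin{proof}
By the group completion theorem \cite[Theorem 9]{Nik}, there is an acyclic map $A_\infty\to A^\gp$, where $A_\infty$ is a telescope of translations of $A$. Its pullback $J'\to S^n$ along $x$ is acyclic, hence a stable equivalence. The stable inverse factors through a finite subcomplex $J\subset J'$, and $J\to A_\infty$ factors through a stage of the telescope.
\end{proof}

Proper quasi-smooth families satisfy closed gluing by \cite[Lemma 2.3.4]{Mod}. Projective ones need not, since ample bundles on adjacent simplices may fail to match. We therefore use polarizations. Let $\sQ$ be $\sS_d(Y)$ or $\sP_d(Y)$. Let $\sQ^\pic$ classify cycles $Z$ in $\sQ$ with a $\Q$-line bundle, that is, a point of the rationalized Picard spectrum of $Z$. Let $\sQ^\amp\subset\sQ^\pic$ be the subpresheaf where this bundle is relatively ample. Then $\sQ^\amp$ satisfies closed gluing. The following result is proved in Appendix~\ref{app}, using only the two lemmas above, Lemma~\ref{lem:bertini}, Lemma~\ref{lem:curves}, and (A)--(B).

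\begin{prop}\label{prop:pol}
The map $|\sQ^\amp|^\gp\to|\sQ^\pic|^\gp$ is an equivalence. Hence the trivial line bundle provides a section of $|\sQ^\amp|^\gp\to|\sQ|^\gp$, compatible with the inclusion $\sS_d(Y)\subset\sP_d(Y)$.
\end{prop}

The next lemma was announced, for proper schemes, in \cite[Question 3.3.16]{Mod}.

\begin{lem}\label{lem:inverse}
The monoids $|\sP_d(Y)|$ and $|\sP_d(Y)^\amp|$ are grouplike.
\end{lem}

\begin{proof}
Let $\sE$ be a bundle on $\PP^1\times\A^1$ with $\sE_0=\sO(1)\oplus\sO(-1)$ and $\sE_1=\sO^2$. On $\pi\colon\PP(\sE)\to\PP^1\times\A^1$, consider the sum of $T_\pi$ and the tautological line bundle. Over $1$, it has a nowhere vanishing section. Over $0$, take the Euler vector field of the splitting and a nonzero section of $\sE_0$. Their zero locus has the form $\Spec k\sqcup N$. Scaling both sections to zero gives a chain of three families over $\A^1$ from $\Spec k\sqcup N$ to $\varnothing$. One ample bundle on $\PP(\sE)$ polarizes the whole chain. Thus $Z\times N$ is an inverse of $Z$.
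\end{proof}

Let $T$ be an affine $K$-scheme of finite type. A \emph{cobordism} is a cycle over $T\times\A^1$. Let $h_d(T,Y)$ be the Grothendieck group of cycles of dimension $d$ over $T$, modulo the identification of the two ends of each cobordism. Lemmas \ref{lem:approx} and \ref{lem:inverse} and Proposition~\ref{prop:pol} give:

\begin{cor}\label{cor:rep}
The homomorphism $h_d(T_J,Y)\to[J,|\sP_d(Y)|]$ becomes surjective in the colimit over subdivisions of $J$.
\end{cor}

\subsection{A Bertini lemma}\label{ssec:bertini}

\begin{lem}\label{lem:bertini}
Let $U$ be a $K$-scheme of finite type, $X\subset\PP^N_U$ a derived closed subscheme, and $n\geq\dim U$. Let $\sE$ be a bundle of rank $c$ on $X$, generated by a finite-dimensional space $E$ of sections, and let $s_0$ be a section of $\sE(n)$. Then a general $s\in E\otimes\Gamma(\PP^N,\sO(n))$ satisfies
\[
\dim V(s_0+s)_u\leq\max(\dim X_u-c,0)\qquad\text{for all }u\in U.
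\]
\end{lem}

\begin{proof}
It suffices to show that, for each geometric point $u$, the bad sections have codimension at least $n+1$. Fix a basis of $E$. Cover $X_u$ by finitely many opens on which some coordinate is invertible and some $c$ basis vectors trivialize $\sE$. On such an open, fix the remaining components of $s$. Then $s_0+s=(g_1+p_1,\dotsc,g_c+p_c)$, where the $g_i$ are fixed and the $p_i$ are arbitrary polynomials of degree at most $n$. If the inequality fails on this open, some $g_i+p_i$ vanishes on a positive-dimensional component of the zero locus of the preceding ones. This imposes at least $n+1$ independent affine conditions on $p_i$.
\end{proof}

A line bundle on $X$ will be called \emph{positive} if it has the form $H^n\otimes L$, where $H$ is very ample over $U$, $L$ is globally generated, and $n>\dim U$. If $U$ is affine, or if $X$ is projective over the field, the positive bundles form a subsemigroup that generates $\Pic(X)$.

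\section{Cobordisms of local complete intersections}

We construct the basic cobordism in \S\ref{ssec:curves}. In \S\ref{ssec:union} we deduce a formula for the sum of two divisors, and with it an action of $\Omega^*$ on the groups $h_*$. In \S\ref{ssec:gen} we show that these groups are generated by tight cycles.

\subsection{Two families of curves}\label{ssec:curves}

Let $\Gm$ act on $A=\Spec k[x]$ by scaling, and trivially on $\A^1=\Spec k[s]$. Let $P=A\cup\{\infty\}$ be the projective completion of $A$, with origin $o$ and coordinate $y=1/x$ at $\infty$. We map $P$ to $A$ by the \emph{constant} map with value $0$. For $a,b\in\Q$, let $\Lambda[a,b]$ be the equivariant $\Q$-line bundle $\sO(b\cdot\infty-a\cdot o)$ on $P$.

\begin{constr}\label{constr}
We define four smooth surfaces over $A\times\A^1$, each containing a copy of a curve $G\simeq P$ in its fiber over $s=0$.
\begin{itemize}
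\item $V_3$ is the blow-up of $A\times\A^1$ at $x=s=0$, with exceptional curve $G$.
\item $V_1$ is the blow-up of $V_3$ at the point where $G$ meets the strict transform of $\{x=0\}$. The new exceptional curve is identified with $P$ by $y=s^2/x$.
\item $V_2=G\times\A^1$.
\item $V_4$ is the blow-up of $P\times\A^1$ at $y=s=0$, with exceptional curve $G$.
\end{itemize}
Let $t$ and $t'=1/t$ be coordinates on $G$. A neighborhood of $G$ is covered by the two charts below, in which $G$ is the zero locus of the second coordinate:
\[
\begin{array}{c|c|c|l}
 &\text{first chart}&\text{second chart}&\\ \hline
V_1&(t,x)&(t',y)&s=tx=t'y\\
V_2&(t,v)&(t',v)&s=v\\
V_3&(t,x)&(t',u)&s=tx=u\\
V_4&(t,v)&(t',y)&s=v=t'y.
\end{array}
\]
Set $V=V_1\sqcup_GV_2$ and $V'=V_3\sqcup_GV_4$. We mark the section of $V\to\A^1$ given by the strict transform of $\{x=0\}$, and the section $o\times\A^1$ of $V'\to\A^1$.
\end{constr}

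\begin{lem}\label{lem:curves}
The schemes $V$ and $V'$ are $\Gm$-equivariant syntomic families of curves over $\A^1$, smooth along the marked sections. They map properly to $A\times\A^1$, isomorphically over $x\neq 0$.
\begin{enumerate}
\item[(i)] Their fibers over $s=0$ are isomorphic as marked equivariant $A$-schemes.
\item[(ii)] Their fibers over $s=1$ are $(A,0)\sqcup P$ and $A\sqcup(P,o)$, respectively.
\item[(iii)] For rational numbers $0<a<b$, they carry equivariant $\Q$-line bundles, ample over $A\times\A^1$, which correspond under (i). Their restrictions to $s=1$ are
\[
(A,\sO)\sqcup(P,\Lambda[a,b])\quad\text{and}\quad(A,\sO(-a\cdot 0))\sqcup(P,\Lambda[0,b]).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The surfaces $V$ and $V'$ have normal crossings and $s$ is a nonzerodivisor on them, so they are syntomic over $\A^1$. The other initial assertions and (ii) are clear.

(i) In the first chart, both special fibers are given by $xv=0$ and $tx+v=0$, that is, by $tx^2=0$. In the second chart, they are given by $yv=t'y+v=0$ and by $uy=u+t'y=0$, that is, both by $t'y^2=0$. The transition function is $y=t^2x$ for $V$, and $y=tv=-t^2x$ for $V'$. The two charts miss only the marked point $o\in P$. So $y\mapsto -y$ gives the isomorphism.

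(iii) Take $\sO(-bG-(a+b)P)$ on $V_1$, and pull back its restriction to $G$ to $V_2$. On $V_3$ and $V_4$, take the pullbacks of $\sO(-a\cdot 0)$ and $\Lambda[0,b]$, twisted by $-(b-a)G$. All four bundles restrict to $\Lambda[a,b]$ on $G$, so they glue. In both special fibers they restrict to $\Lambda[0,a]$ on $P$ and to $\sO(-b\cdot 0)$ on $A$. They are thus relatively ample, and they agree on the reduced special fiber. The nilradical of the special fiber is the trivial line bundle on $G$ generated by $tx$. Since $H^1(G,\sO)=0$, the bundles agree on the whole fiber.
\end{proof}

\subsection{Sums of divisors}\label{ssec:union}

Let $W$ be a cycle of dimension $d+1$ over $T$, and let $s_1$ and $s_2$ be sections of line bundles $L_1$ and $L_2$ on $W$. Put $D_i=V(s_i)$ and $D_{12}=V(s_1,s_2)$. Let $P_i\to D_{12}$ be the projective completion of $L_i|_{D_{12}}$, and let $P_1\vee P_2$ be the union of $P_1$ and $P_2$ along their zero sections.

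\begin{prop}\label{prop:union}
In $h_d(T,Y)$, we have
\[
[V(s_1s_2)]=[D_1]+[D_2]+[P_1\vee P_2]-[P_1]-[P_2].
\]
Suppose that $d\geq 1$ and that $D_1$, $D_2$, and $D_{12}$ are syntomic over a closed subscheme $T_0\subset T$. Then this relation is a signed sum of cobordisms that are syntomic over $T_0\times\A^1$.
\end{prop}

\begin{proof}
The sections define a map $W\to[\A^2/\Gm^2]$. Write $\A^2=A\times A'$, and let $P$ and $P'$ be the completions of the two axes, mapped to the origin. For an equivariant curve $X$ with a smooth fixed point, attach $X\times\A^1$ to the marked sections of $V$ and $V'$. This creates a node in each fiber, so the families stay syntomic. They form a chain of two cobordisms
\[
(X\vee A)\sqcup P\sim A\sqcup(X\vee P).
\]
Apply this with $X=A'$, and then with the axes exchanged and $X=P$:
\[
(A\vee A')\sqcup P\sim A\sqcup(P\vee A'),\qquad(P\vee A')\sqcup P'\sim A'\sqcup(P\vee P').
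\]
These families are $\Gm^2$-equivariant. They are quasi-smooth over $\A^2\times\A^1$, since their total spaces are local complete intersections. They have equivariant relatively ample bundles: glue those of Lemma~\ref{lem:curves}(iii) to one on $X$, after twisting by a character. Pulling back to $W$ gives the relation.

Each pulled-back family has finite fibers over $(D_1\cup D_2)-D_{12}$, fibers of dimension at most $1$ over $D_{12}$, and is empty elsewhere. The last assertion follows by counting dimensions.
\end{proof}

\begin{cor}\label{cor:cap}
Let $W$ be a cycle of dimension $d$ over $T$, with a $k$-morphism to a smooth quasi-projective $k$-scheme $U$. Then $[X\to U]\mapsto[W\times_UX]$ defines a homomorphism
\[
\Omega^c(U)\to h_{d-c}(T,Y),\qquad\alpha\mapsto W\cap\alpha .
\]
\end{cor}

\begin{proof}
By (D), we must check the double point relation. A double point degeneration is a cobordism from its smooth fiber to a sum of two divisors $D_1$ and $D_2$ such that $L_1\otimes L_2$ is trivial on $D_{12}$. In this case $P_1\simeq P_2$. Moreover, deformation to the normal bundle of the zero section is a cobordism from $P_1$ to $P_1\vee P_2$. So Proposition~\ref{prop:union} reduces to $[V(s_1s_2)]=[D_1]+[D_2]-[P_1]$, as required.
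\end{proof}

The following properties are checked on generators. The operation $\cap$ is $\Omega_*(k)$-linear. For $\pi\colon U'\to U$ projective, $W\cap\pi_*\alpha=(W\times_UU')\cap\alpha$. If $\pi$ is smooth and $W\to U$ factors through $U'$, then $W\cap\pi^*\alpha=W\cap\alpha$. Finally, if $L$ is globally generated on $U$, then
\[
W\cap(c_1(L)\alpha)=V(s)\cap\alpha
\]
for \emph{every} section $s$ of $L|_W$. Indeed, this holds for the pullback of a general section by Bertini's theorem, and any two sections are joined by a line.

\subsection{Generation by tight cycles}\label{ssec:gen}

\begin{prop}\label{prop:gen}
For every $d\in\Z$, the group $h_d(T,Y)$ is generated by tight cycles.
\end{prop}

\begin{proof}
Let $Z$ be a cycle whose maximal fiber dimension is $\delta>\max(d,0)$. We show that $[Z]$ is an integral combination of cycles with fibers of dimension less than $\delta$.

\emph{Step 1: the blow-up.} Embed $Z$ in $\PP^N\times Y\times T$, with $N$ large. A twist of the conormal sheaf is globally generated, and defines a map from $Z$ to a Grassmannian $\mathrm{Gr}$. Put $B=\PP^N\times\mathrm{Gr}$. The conormal sheaf $\sN$ of $Z\subset B\times Y\times T$ is then an extension of two bundles pulled back from $B$. Let $\sE$ be their direct sum on $B$, and let $c$ be its rank.

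Let $W=\Bl_Z(B\times Y\times T)$, with exceptional divisor $E=\PP(\sN)$. This is a cycle of dimension $d+c=\dim(B\times Y)$. Its fibers have dimension at most $\max(d+c,\delta+c-1)=\delta+c-1$.

\emph{Step 2: recovering $Z$ from $W$.} Embed $Y$ in $\PP^{N'}$ and put $B'=B\times\PP^{N'}$. Choose a very ample bundle $L$ on $B'$ such that $H=L(-E)$ is very ample on $W$ and $\sO(1)\otimes L$ is globally generated on $\pi\colon\PP_{B'}(\sE)\to B'$. The class
\[
\theta=\pi_*\bigl(c_1(\sO(1)\otimes L)^{c-1}\bigr)\in\Omega^0(B')
\]
has degree $1$, so it is a unit by (D). Hence $[Z]=Z'\cap\theta^{-1}$, where $Z'$ is the zero locus of $c-1$ zero sections of $\sO(1)\otimes L$ on $\PP_Z(\sE)$. Scaling the extension class deforms $\sE|_Z$ to $\sN$. So we may replace $Z'$ by the zero locus of $c-1$ zero sections of $H|_E$.

The bundle $H$ defines a map $W\to\PP^b$. The map $H\to L$ and generating sections $\sO^a\to L$ lift it to a map from $W$ to $B''=\PP_{\PP^b}(\sO(1)\oplus\sO^a)$. The divisor $E$ is the pullback of the smooth divisor $E''=\PP_{\PP^b}(\sO^a)$. With $U=B'\times B''$, we obtain
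\[
[Z]=W\cap\alpha,\qquad\alpha=[E'']\cdot c_1(\sO_{\PP^b}(1))^{c-1}\cdot\theta^{-1}\in\Omega^c(U).
\]

\emph{Step 3: moving $\alpha$.} Let $\tilde U\to U$ be obtained by replacing $\mathrm{Gr}$ with the full flag variety. Then $\tilde U$ is a tower of projective bundles, both over $U$ and over $k$. So pushforward from $\tilde U$ to $U$ is surjective, and $\Omega^*(\tilde U)$ is generated over $\Omega_*(k)$ by first Chern classes. By linearity, we may replace $\alpha$ with the pushforward of a product $c_1(L_1)\dotsm c_1(L_r)$ from $X=\tilde U\times M$, where $M$ is smooth and projective. Here $r=c+\dim X-\dim U$.

Let $H_X$ be very ample on $X$. By the formal group law and the nilpotence of Chern classes, the function $n\mapsto\prod_ic_1(L_i\otimes H_X^n)$ is annihilated by a power of the difference operator. Its value at $0$ is therefore an integral combination of its values at arbitrarily large $n$. Since $W\times_UX\to X\times T$ is a closed immersion, we may thus assume that each $L_i$ is globally generated on $X$ and positive on $W\times_UX$. Then $W\cap\alpha$ is the zero locus of general sections of the $L_i$ on $W\times_UX$. By Lemma~\ref{lem:bertini}, its fibers have dimension at most $\delta-1$.
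\end{proof}

\section{The flattening theorem}

We now prove Theorem~\ref{thm:flat}. By (A) and Lemma~\ref{lem:inverse}, we must show that
\[
|\sS_d(Y)|^\gp\to|\sP_d(Y)|
\]
is an equivalence for every $K$. It is surjective on homotopy groups by Corollary~\ref{cor:rep} and Proposition~\ref{prop:gen}. For $d\leq 0$, fundamental classes give injectivity (\S\ref{ssec:nonpos}). For $d>0$, we must flatten a family while keeping it flat where it already was. This occupies \S\ref{ssec:pairing} and \S\ref{ssec:pos}.

\subsection{Nonpositive dimension}\label{ssec:nonpos}

\begin{prop}\label{prop:nonpos}
Theorem~\ref{thm:flat} holds for $d\leq 0$.
\end{prop}

\begin{proof}
Let $d=0$ and $E=\MGL\otimes Y_+$. By Lemma~\ref{lem:acyclic}, it suffices to prove the following: if $J$ is a finite complex and $z\colon J\to|\sS_0(Y)|$ becomes homotopic to a constant in $|\sP_0(Y)|$, then it does so in $|\sS_0(Y)|^\gp$. (For injectivity on $\pi_0$, take $J=S^0$.)

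Apply Lemma~\ref{lem:approx} to the inclusion of $\sS_0(Y)$ into the presheaf of proper quasi-smooth families of virtual dimension $0$ with a map to $Y$. We get such a family over a triangulated cone on $J$, which is finite syntomic over $T_J$ and represents $z$ there. Its fundamental class defines a map from the cone to $(\Omega^\infty_\T E)(K)$. The restriction of this map to $J$ is $\fc\circ z$, because the family over $T_J$ is pulled back from the smooth Hilbert scheme $\Hilb(\A^N\times Y)$ of finite local complete intersections. Thus $\fc\circ z$ is homotopic to a constant, and (C) gives the claim.

We now pass from $d\leq 0$ to $d-1$. The constant map $\PP^1\to\{\infty\}$ splits off reduced summands $\tilde\bS\subset\bS_d(Y\times\PP^1)$ and $\tilde\bP\subset\bP_d(Y\times\PP^1)$. By induction, $\tilde\bS\simeq\tilde\bP$. Taking the fiber $Z_0$ of a cycle $Z$ over $0\in\PP^1$ gives compatible maps
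\[
\tilde\bS\to\bS_{d-1}(Y),\qquad\tilde\bP\to\bP_{d-1}(Y).
\]
The first is multiplication by $\tau$, hence an equivalence by (B). In $\Omega^1(\PP^1\times\PP^1)$, we have
\[
[\Delta]=[\PP^1\times\infty]+[0\times\PP^1]-[\PP^1]\cdot[(0,\infty)].
\]
By the proof of Corollary~\ref{cor:cap}, this relation is realized by finitely many cobordisms, which we may apply to $Z$ as correspondences. On $\tilde\bP$, it expresses the identity as a function of $Z_0$. So the second map is injective on homotopy groups, and hence so is $\bS_{d-1}(Y)\to\bP_{d-1}(Y)$.
\end{proof}

\subsection{An intersection pairing}\label{ssec:pairing}

Fix $d\geq 1$, and assume Theorem~\ref{thm:flat} in dimensions less than $d$, for all targets. Let $\sC$ be the cofiber of the map of spectra $|\sS_d(Y)|^\gp\to|\sP_d(Y)|$. Fix a pair of finite complexes $(J,J_0)$, and write $T=T_J$ and $T_0=T_{J_0}$.

Call a cycle over $T$ \emph{good} if it has nonnegative dimension and is syntomic over $T_0$. A good cycle $Z$ of dimension $d$ has a class $\langle Z\rangle$ in the relative cohomology group $\sC^0(J,J_0)$. These classes have the following properties.
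\begin{enumerate}
\item[(a)] They are additive, and invariant under cobordisms that are syntomic over $T_0\times\A^1$. If $Z$ is syntomic over $T$, then $\langle Z\rangle=0$.
\item[(b)] Let $V$ be good of dimension $m<d$, with a map to a smooth projective $k$-scheme $U$. If $\Gamma\to U$ is projective and syntomic of relative dimension $d-m$, then $\langle V\times_U\Gamma\rangle=0$.
\item[(c)] In the situation of Proposition~\ref{prop:union}, if $D_1$, $D_2$, and $D_{12}$ are good, then $\langle V(s_1s_2)\rangle=\langle D_1\rangle+\langle D_2\rangle$.
\end{enumerate}
Property (a) is immediate. For (b), fiber product with $\Gamma$ is a map $\sP_m(Y\times U)\to\sP_d(Y)$ that preserves tight cycles. The class therefore comes from the cofiber in dimension $m$, which is zero. For (c), note that every line bundle on $D_{12}$ is pulled back from a product of projective spaces. So the three correction terms vanish by (b).

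\begin{lem}\label{lem:pairing}
For good cycles $W$ of dimension $d+r$, there are symmetric multilinear maps
\[
\Pic(W)^r\to\sC^0(J,J_0),\qquad(L_1,\dotsc,L_r)\mapsto\langle W;L_1,\dotsc,L_r\rangle,
\]
equal to $\langle W\rangle$ for $r=0$, with the following property. If $s$ is a section of $L_1$ such that $V(s)$ is good, then
\[
\langle W;L_1,\dotsc,L_r\rangle=\langle V(s);L_2,\dotsc,L_r\rangle .
\]
\end{lem}

\begin{proof}
Suppose first that the $L_i$ are positive. By Lemma~\ref{lem:bertini}, there is a tuple of sections $\mathbf s=(s_1,\dotsc,s_r)$ with $V(\mathbf s)$ good. We define the pairing to be $\langle V(\mathbf s)\rangle$. If $\mathbf s'$ is any other such tuple, consider
\[
(1-u)\mathbf s+u\mathbf s'+u(1-u)\mathbf s'',\qquad u\in\A^1 .
\]
Apply Lemma~\ref{lem:bertini} over $T_0\times(\A^1-\{0,1\})$, to one entry at a time. For general $\mathbf s''$, the zero locus is a cobordism that is syntomic over $T_0\times\A^1$. So the pairing is well defined and symmetric.

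Let $L_1'$ be another positive bundle. Choose $s_2,\dotsc,s_r$ general, and then general sections $s_1$ and $s_1'$ of $L_1$ and $L_1'$. In $W'=V(s_2,\dotsc,s_r)$, the two divisors and their intersection are good, since $d\geq 1$. Using the section $s_1s_1'$ of $L_1\otimes L_1'$, we get additivity from (c). The pairing thus extends uniquely to a multilinear map on $\Pic(W)^r$.

For the last assertion, we may assume that $L_2,\dotsc,L_r$ are positive. Choose $L_1'$ such that $L_1'$ and $L_1\otimes L_1'$ are positive. Choose $s_2,\dotsc,s_r,s_1'$ general with respect to both $W$ and $V(s)$. Now apply (c) to the sections $s$ and $s_1'$ on $W'$.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $V$ be good of dimension $m$, and let $\sE$ be a vector bundle on $V$. Consider a pairing on $\PP(\sE)$ whose entries are products of powers of $\sO(1)$ with pullbacks from $V$. If more than $m-d$ of the entries are pulled back from $V$, the pairing is zero.
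\end{lem}

\begin{proof}
If $m\geq d$, use multilinearity to make $m-d+1$ of these entries positive on $V$, and cut $V$ by general sections. By Lemma~\ref{lem:pairing}, this reduces us to the case $m<d$. Now $\sE$ and all the line bundles on $V$ are pulled back from a product $U$ of Grassmannians. By multilinearity, we may assume that the entries are pulled back from bundles on $\PP_U(\sE)$ that are positive over $U$. By Lemma~\ref{lem:bertini}, general sections of these cut out a chain of subschemes that are syntomic over $U$. If $\Gamma$ is the last of them, the pairing equals $\langle V\times_U\Gamma\rangle$, which is zero by (b).
\end{proof}

In the next two lemmas, $W$ is good of dimension $d+r$ and $\mathbf L\in\Pic(W)^r$.

\begin{lem}\label{lem:blowup}
Let $V\subset W$ be a quasi-smooth closed immersion of positive virtual codimension, with $V$ good. Then $\langle\Bl_VW;\mathbf L\rangle=\langle W;\mathbf L\rangle$.
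\end{lem}

\begin{proof}
Let $\tilde W=\Bl_{V\times\infty}(W\times\PP^1)$. Its fiber over $0$ is $W$. Its fiber over $\infty$ is the sum of the divisors $\Bl_VW$ and $\PP_V(\sN\oplus\sO)$. All these cycles are good, by a dimension count. Computing $\langle\tilde W;\sO_{\PP^1}(1),\mathbf L\rangle$ in two ways gives
\[
\langle W;\mathbf L\rangle=\langle\Bl_VW;\mathbf L\rangle+\langle\PP_V(\sN\oplus\sO);\mathbf L\rangle .
\]
The last term vanishes by Lemma~\ref{lem:vanish}.
\end{proof}

\begin{lem}\label{lem:pb}
If $\sE$ is a vector bundle of rank $c\geq 1$ on $W$, then
\[
\langle\PP(\sE);\underbrace{\sO(1),\dotsc,\sO(1)}_{c-1},\mathbf L\rangle=\langle W;\mathbf L\rangle .
\]
\end{lem}

\begin{proof}
We use induction on $c$, the case $c=1$ being trivial. By Lemma~\ref{lem:vanish}, the left-hand side does not change if a copy of $\sO(1)$ is twisted by a line bundle from $W$.

Neither side changes if we replace $W$ by $W\times\PP^c$ and add $c$ copies of $\sO_{\PP^c}(1)$ to $\mathbf L$. So we may assume that $W$ has dimension at least $c$. By Lemma~\ref{lem:bertini}, some twist of $\sE$ then has a section whose zero locus $V$ is good. Applying Lemma~\ref{lem:blowup} to both sides, we may replace $W$ by $\Bl_VW$. Now $\sE$ has a line subbundle $M$. The good divisor $\PP(\sE/M)\subset\PP(\sE)$ is the zero locus of a section of $\sO(1)\otimes M^{-1}$. We conclude by Lemma~\ref{lem:pairing} and the induction hypothesis.
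\end{proof}

\subsection{Positive dimension}\label{ssec:pos}

\begin{prop}\label{prop:zero}
All the pairings $\langle W;\mathbf L\rangle$ vanish.
\end{prop}

\begin{proof}
We use induction on the \emph{excess} $e$ of $W$, that is, its maximal fiber dimension over $T$ minus its virtual dimension. We may assume that the entries of $\mathbf L$ are positive. General sections then cut out a good cycle $Z$ of dimension $d$ and excess at most $e$, and we must show that $\langle Z\rangle=0$. If $e\leq 0$, this is (a).

Otherwise, embed $Z$ in $\PP^N\times Y\times T$, with virtual codimension $c\geq 1$. Let $W'$ be the blow-up and $E=\PP(\sN)$ its exceptional divisor. Both are good. The cycle $W'$ has dimension $d+c$ and fibers of dimension at most $d+e+c-1$, so its excess is less than $e$. By Lemmas \ref{lem:pb} and \ref{lem:pairing},
\[
\langle Z\rangle=\langle E;\sO(1),\dotsc,\sO(1)\rangle=\langle W';\sO(E),\sO(-E),\dotsc,\sO(-E)\rangle=0.\qedhere
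\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
By Proposition~\ref{prop:nonpos} and induction on $d$, it remains to show that the spectrum $\sC$ of \S\ref{ssec:pairing} is zero. Suppose that $\pi_n\sC$ is its lowest nonzero homotopy group. By surjectivity on $\pi_0$, we have $n\geq 1$.

Put $A=|\sS_d(Y)^\amp|$ and $B=|\sP_d(Y)^\amp|$; the latter is grouplike. The map of pairs $(B,A^\gp)\to(\Omega^\infty\sC,0)$ induces a homomorphism
\[
u\colon H_n(B,A^\gp)\to\pi_n\sC,
\]
which is invariant under translation by $\pi_0A$. By Lemma~\ref{lem:approx}, every map from a finite pair to $(B,A)$ is represented by a good cycle. By Proposition~\ref{prop:zero}, $u$ therefore vanishes on the image of $H_n(B,A)$. The group completion theorem gives $H_n(B,A^\gp)=H_n(B,A)[\pi_0A^{-1}]$, so $u=0$. But the composite of $u$ with the Hurewicz map is the natural map $\pi_n(B,A^\gp)\to\pi_n\sC$, which is surjective by Proposition~\ref{prop:pol}. This is a contradiction.
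\end{proof}

\section{The infinite loop spaces of negative weight}

We show in \S\ref{ssec:dec} that cycles of positive dimension are decomposable, and we deduce Theorem~\ref{thm:main} in \S\ref{ssec:proof}. We pass to complex points in \S\ref{ssec:real}. The counterexample for general tangential structures is given in \S\ref{ssec:counter}.

\subsection{Decomposability}\label{ssec:dec}

\begin{prop}\label{prop:dec}
Let $T$ be an affine $K$-scheme of finite type and $d\geq 1$. Then
\[
h_d(T)=\sum_{i>0}\Omega_i(k)\cdot h_{d-i}(T).
\]
\end{prop}

\begin{proof}
We may assume that $T$ is connected. Write $\equiv$ for congruence modulo the right-hand side. By Proposition~\ref{prop:gen}, it suffices to treat a syntomic cycle $Z\subset\PP^N_T$. Let $n>d+\dim T$, and let $Z'\subset Z\times\PP^d$ be the zero locus of $d$ general sections of $\sO(n,1)$. Then $[Z']=Z\cap\gamma$, where $\gamma\in\Omega^0(\PP^N)$ is the pushforward of $c_1(\sO(n,1))^d$. Since $\gamma$ has degree $1$, (D) gives $[Z]\equiv[Z']$.

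By Lemma~\ref{lem:bertini} over $\PP^d\times T$, the projection $Z'\to\PP^d\times T$ is finite. It is quasi-smooth of virtual dimension $0$, hence syntomic, say of degree $m$. It is therefore pulled back from the universal family $\mathcal Z\to H$ over a connected component of $\Hilb(\PP^N)$.

The quasi-projective schemes $H$ and $\mathcal Z$ are smooth. Indeed, over an Artinian base, a finite syntomic subscheme of $\PP^N$ is a disjoint union of local pieces, each cut out by $N$ equations. Any lift of these equations along a small extension lifts the subscheme. If a section is given, we lift it to $\PP^N$ and adjust the constant terms so that the equations vanish on it.

Applying (D) on $H$, we find
\[
[Z']=(\PP^d\times T)\cap[\mathcal Z]\equiv m\,[\PP^d\times T]\equiv 0.\qedhere
\]
\end{proof}

\subsection{Comparison with MGL}\label{ssec:proof}

Let $R_*=\bP_*[\tau^{-1}]$. This graded commutative algebra in $\SH(k)$ is computed by the telescope $R_d=\operatorname{colim}_n\Sigma^{-n}_\T\bP_{d-n}$ \cite[\S12.1]{BH}. By Proposition~\ref{prop:nonpos} and (B), we have $R_d\simeq\Sigma^{-d}_\T\bS_0\simeq\Sigma^{-d}_\T\MGL$. Since each $\bP_d$ is effective, we obtain a map of graded $\bP_*$-modules
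\[
\rho\colon\bP_*\to f_0R_*,
\]
which is an equivalence in degrees $d\leq 0$. For $d\geq 0$, consider the composite
\[
\mathrm{pt}_d\colon\sP_d\to\Omega^\infty_\T R_d\simeq\Omega^d_\T\Omega^\infty_\T\bS_0\xrightarrow{\ \Omega^d_\T\fc\ }\Omega^\infty_\T\Sigma^{-d}_\T\MGL .
\]
The last arrow is an equivalence by (C).

\begin{lem}\label{lem:fc}
The map $\mathrm{pt}_d$ sends a cycle over a smooth $k$-scheme $X$ to its fundamental class.
\end{lem}

\begin{proof}
Let $d=0$. By Jouanolou's trick, we may assume that $X$ is affine. Both constructions factor through $h_0(X)$. They agree on finite syntomic cycles, which generate this group by Proposition~\ref{prop:gen}. For general $d$, the spectrum $X_+\otimes\T^{\otimes d}$ is a summand of $(X\times(\PP^1)^d)_+$. The class $\tau^d\cdot Z$ corresponds to the cycle $Z\times\{0\}$, of dimension $0$ over $X\times(\PP^1)^d$. Its fundamental class is the $d$-fold suspension of that of $Z$.
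\end{proof}

\begin{thm}\label{thm:spectra}
For every $d\in\Z$, the maps $\bS_d\to\bP_d\to f_0\Sigma^{-d}_\T\MGL$ are equivalences.
\end{thm}

\begin{proof}
The first map is an equivalence by Theorem~\ref{thm:flat}. By Corollary~\ref{cor:cap}, we have ring homomorphisms
\[
\Omega_*(k)\to\pi_0\bP_*\to\pi_0R_*\simeq\MGL_{2*,*}(k).
\]
The composite is bijective by Lemma~\ref{lem:fc} and (E). Let $a_i\in\Omega_i(k)$ be the preimage of $x_i$, so that the $a_i$ generate the ideal $\Omega_{>0}(k)$. In graded $\bP_*$-modules, form
\[
Q=\bigotimes_{i\geq 1}\bP_*/a_i,\qquad I=\operatorname{fib}(\bP_*\to Q).
\]
The module $I$ has an exhaustive filtration whose layers are simplicial suspensions of free modules on generators of positive degree. Hence $I\otimes(-)$ commutes with $f_0$, and $(I\otimes M)_d$ is built from the spectra $M_m$ with $m<d$.

Let $d\geq 1$, and suppose that $\rho$ is an equivalence in degrees less than $d$. Then $I_d\to(I\otimes f_0R_*)_d$ is an equivalence. By (E), we have $(Q\otimes R_*)_d\simeq\Sigma^{-d}_\T H\Z$. Its effective cover vanishes, as motivic cohomology is zero in negative weights. So $(I\otimes f_0R_*)_d\to f_0R_d$ is also an equivalence. Thus the composite
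\[
I_d\to\bP_d\xrightarrow{\ \rho\ }f_0R_d
\]
is an equivalence.

By Corollary~\ref{cor:rep} and Proposition~\ref{prop:dec}, every element of $\pi_n\bP_d(K)$ is a sum of multiples of the $a_i$. It therefore maps to zero in $\pi_nQ_d(K)$ and lifts to $\pi_nI_d(K)$. It follows that both arrows are bijective on homotopy groups over every $K$. Since the spectra are effective, $\rho$ is an equivalence in degree $d$.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:spectra}, Lemma~\ref{lem:fc}, and (A). We also obtain a version with targets.

\begin{cor}
Let $Y$ be a smooth projective $k$-scheme whose diagonal is a sum of external products in $\Omega^*(Y\times Y)$, such as a product of Grassmannians. Then, for $d\geq 0$,
\[
L_{\mathrm{zar}}L_{\A^1}\sS_d(Y)^\gp\simeq\Omega^\infty_\T\Sigma^{-d}_\T(\MGL\otimes Y_+).
\]
\end{cor}

\begin{proof}
By Corollary~\ref{cor:cap}, the decomposition of the diagonal is realized by cobordisms of correspondences. It exhibits $\bP_*(Y)$ as a retract of a finite sum of shifts of $\bP_*$. Hence $\bP_*(Y)\to f_0(\bP_*(Y)[\tau^{-1}])$ is an equivalence. Theorem~\ref{thm:flat} and (B) identify its source and target.
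\end{proof}

\subsection{Complex realization}\label{ssec:real}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
Complex realization $\Real$ preserves colimits and finite products. So Theorem~\ref{thm:main} gives $B_d^\gp\simeq\Real\Omega^\infty_\T E$, where $E=f_0\Sigma^{-d}_\T\MGL$.

Consider the natural map $\Real\Omega^\infty_\T F\to\Omega^\infty\Real F$ for very effective $F$. As functors to connective spectra, both sides preserve colimits \cite[Corollary 3.5.15]{Loops}. The map is an equivalence for $F=\Sigma^n_\T H\Z$ with $n\geq 0$, by the Dold--Thom theorem \cite[\S3.4]{Voe}. By (E), it is thus an equivalence for $F=E/f_nE$. The spectrum $f_nE\simeq\Sigma^n_\T\bP_{d+n}$ is an $n$-fold suspension of a very effective spectrum, so both functors take it to an $n$-connective spectrum. Hence the map is an equivalence for $F=E$.

The spectrum $\Real E$ is connective. By (E), the cofiber of $\Real E\to\Sigma^{-2d}\MU$ has homotopy only in degrees $\leq -2$. Therefore $B_d^\gp\simeq\Omega^\infty\Sigma^{-2d}\MU$.

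The assertion about integral cohomology is Wilson's theorem \cite{Wil}. The rational cohomology of a component is the free commutative algebra on the groups $H^{2d+2j}(\MU;\Q)\simeq H^{2d+2j}(\mathrm{BU};\Q)$ for $j\geq 1$. A polynomial $c$ of degree $d+j$ in the Chern classes defines a map $\MGL\to\Sigma^{d+j}_\T H\Q$, which takes $f_!(1)$ to $f_*c(-T_f)$. Since negation is an automorphism of $\mathrm{BU}$, the classes $\kappa_c$ form a system of generators.
\end{proof}

\subsection{Other tangential structures}\label{ssec:counter}

In \cite[Question 3.3.16(2)]{Mod}, it is asked whether $\Omega^\infty_\T M\beta$ is the motivic group completion of the moduli of proper quasi-smooth schemes with $\beta$-structure, for every smooth stable tangential structure $\beta$. Some restriction on $\beta$ is needed.

\begin{prop}\label{prop:counter}
There is a smooth stable tangential structure of rank $-1$ for which no such equivalence exists.
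\end{prop}

\begin{proof}
For a smooth scheme $Y$, let $\beta_Y$ be the product of $Y$ with the rank $-1$ summand of K-theory. Its moduli stack classifies proper quasi-smooth curves with a map to $Y$, and $M\beta_Y=\Sigma^{-1}_\T\MGL\otimes Y_+$.

If $Z$ is such a curve over a field, then $\pi_0\Gamma(Z,\sO)$ is a finite algebra. So every map $Z\to\mathrm{SL}_2$ is a product of elementary matrices, and is $\A^1$-homotopic to the constant map $1$. The motivic group completions for $Y=\Spec k$ and $Y=\mathrm{SL}_2$ therefore have the same sheaf $\pi_0$. On the other hand, $\mathrm{SL}_2\simeq\T\wedge\Gm$, so the sheaves $\pi_0\Omega^\infty_\T M\beta_Y$ are $\Z$ and $\Z\times\Gm$, respectively. The equivalence thus fails for at least one of these two structures.
\end{proof}

\appendix
\section{Polarizations}\label{app}

We prove Proposition~\ref{prop:pol}, by showing that twisting with a polarization is a locally unipotent operation. We write $\Q$-line bundles additively. Every line bundle on a finite cycle is relatively ample, so we may assume that $d\geq 1$ when $\sQ=\sS_d(Y)$.

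\subsection{Reduction to unipotence}

For $j\geq 1$, let $\sQ^{j,\pic}$ classify cycles in $\sQ$ with relatively ample $\Q$-line bundles $H_1,\dotsc,H_j$ and a further $\Q$-line bundle $L$. Let $\sQ^{j,\amp}$ be the subpresheaf where $L$ is relatively ample. It satisfies closed gluing. Since every cycle has a polarization, $\sQ^\amp$ and $\sQ^\pic$ are the colimits of the \v Cech nerves $\sQ^{\bullet+1,\amp}$ and $\sQ^{\bullet+1,\pic}$. So it suffices to treat each $j$ separately.

Let $\psi$ be the endomorphism $L\mapsto L+H_1$ of $\sQ^{j,\amp}$. Its telescope is $\sQ^{j,\pic}$. It is therefore enough to show that $\psi-1$ is locally nilpotent on the homotopy groups of $|\sQ^{j,\amp}|^\gp$. By Lemmas \ref{lem:approx} and \ref{lem:acyclic}, this follows from the next statement.

\begin{lem}\label{lem:unip}
For every $z=(Z,H_1,\dotsc,H_j,L)$ in $\sQ^{j,\amp}(T_J)$, we have $(\psi-1)^rz=0$ in $[J,|\sQ^{j,\amp}|^\gp]$ for large $r$.
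\end{lem}

\subsection{Proof of unipotence}

Choose $m\geq 1$ such that $M=mH_1$ is a positive line bundle on $Z$. For a polarized cycle $w=(W,H_i,L)$ with a map to $Z$, let $\sigma w$ be obtained by adding $M/m$ to $L$. Then $\psi^nz=\sigma^nz$ for all $n\geq 0$.

Let $D\subset W$ be the zero locus of a section of $M$, and let $P_D\to D$ be the projective completion of $M|_D$. Pull back the two families of Lemma~\ref{lem:curves} along $W\to[A/\Gm]$. If $F$ and $F-bM$ are ample $\Q$-line bundles on $W$, we obtain polarized cobordisms
\[
(W,F)\sqcup(P_D,F+\Lambda[a,b])\sim(W,F-aM)\sqcup(P_D,F+\Lambda[0,b]).
\]
To see that the bundles are ample, note that $F+\Lambda[a',b']$ restricts to $F-a'M$ and $F-b'M$ on the two sections of $P_D$. It is thus ample for $0\leq a'<b'\leq b$. The underlying families do not depend on $(F,a,b)$, so we can use them for several polarizations at once. They are syntomic if $W$ and $D$ are.

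Fix a small rational $\epsilon>0$. Apply this relation to $w$, with $(a,b)=(\epsilon,2\epsilon)$ for all the bundles. Then apply it to $\sigma w$, with the same choice for the $H_i$ and with $(a,b)=(\epsilon+1/m,2\epsilon+1/m)$ for $L+M/m$. Since $M+\Lambda[1,1]=0$ on $P_D$, the second and third terms are the same in the two relations. Subtracting, we get polarized cycles $w'$ and $w''$, with underlying scheme $P_D$, such that $(\sigma-1)w=w'-w''$. The same $\epsilon$ works for every $\sigma^nw$, because $M$ is globally generated. Hence
\[
(\sigma-1)^{r+1}w=(\sigma-1)^r(w'-w'')\qquad\text{for all }r\geq 0.
\]

We iterate this, starting from $z$ and using general sections $s_1,s_2,\dotsc$ of $M$ on $Z$. After $i$ steps, the cycles that occur are $(\PP^1)^i$-bundles over $V(s_1,\dotsc,s_i)$. If $\sQ=\sP_d(Y)$, they are eventually empty, and we are done.

If $\sQ=\sS_d(Y)$, we stop after $d$ steps. By Lemma~\ref{lem:bertini}, all the cobordisms used so far are syntomic. It remains to treat a cycle $w$ that is a $(\PP^1)^d$-bundle over the finite syntomic cycle $C=V(s_1,\dotsc,s_d)$. This bundle and its $\Q$-line bundles are pulled back from a product $U$ of projective spaces, where the line bundles are ample relative to $U$. Over a finite cycle, relative ampleness implies ampleness. Pulling back this family and adding $\sO(1,\dotsc,1)/m$ to $L$ therefore defines a map of monoids
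\[
\sS_0(Y\times U\times(\PP^N)^r)\to\sQ^{j,\amp}.
\]
Let $g\colon C\to\PP^N$ be a map given by $M$. The class $(\sigma-1)^rw$ is the image of the alternating sum of the $2^r$ cycles $C$ whose components in $(\PP^N)^r$ are either $g$ or the base point. By (B), this sum lies in the summand
\[
\MGL\otimes(Y\times U)_+\otimes(\PP^N)^{\wedge r}.
\]
This summand is $r$-connective, so the class vanishes for $r>\dim J$. This proves Lemma~\ref{lem:unip} and Proposition~\ref{prop:pol}.\qed

\end{document}
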